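\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\swapnumbers
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\step}[1]{\medskip\noindent STEP #1.\par\nopagebreak\noindent}

\title{\bf Chiral order in the presence of bond constraints.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether a projected entangled pair state of finite bond dimension
can carry gapped chiral order. For translation invariant Gaussian states this
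is impossible, and the same has been expected for interacting states. We give a
counterexample. Specifically, we construct a single charge conserving fermionic
tensor whose state is translation invariant, has exponentially decaying
correlations, and has Hall conductance $\pm1/2\pi$. This state is the unique
gapped zero energy state of an exponentially decaying Hamiltonian, which is joined
to a free Chern insulator by a gapped path. The construction limits the density of
long pairs in a pairing wave function, and controls the error modulo the
constraints which define that wave function.
\end{abstract}

\section{Introduction}

In the heuristic theory of two dimensional quantum matter, gapped ground states
are described by projected entangled pair states (PEPS), cf.~\cite{CPSV}. One
attaches finitely many virtual degrees of freedom to each bond, constrains them
to agree at its two ends, and sums over them. Many gapped phases contain an exact
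state of this form. For chiral phases, such as the integer quantum Hall phases,
it has remained open whether any gapped representative does.

The evidence has pointed to a negative answer. Dubail and Read~\cite{DR} and Wahl,
Tu, Schuch and Cirac~\cite{WTSC} found Gaussian PEPS with nonzero Chern number, but
their correlations decay as a power. This cannot be avoided: a translation invariant
Gaussian PEPS with exponentially decaying correlations has Chern number
zero~\cite{DR,Read}. The interacting chiral PEPS studied later also show long range
tails~\cite{YWTSC,PCS}, and the obstruction is commonly expected to hold for
all PEPS, cf.~the discussions in~\cite{CPSV,HVPV}. Tensor networks are known to
approximate chiral states when the bond dimension is allowed to
grow~\cite{BC,SM}; see~\cite{LM} for an obstruction at fixed bond dimension in
entanglement renormalisation. For the related question of commuting Hamiltonians
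there is a no-go theorem~\cite{KF}, and there are chiral models with infinite
dimensional sites~\cite{JST}. In this paper we show that the expected obstruction
for PEPS does not exist.

Our approach has a parallel in the work of Baumg\"artel and Grundling~\cite{BG} on
systems with both charges and constraints. There a constraint set matters only
through the left ideal which it generates (cf.~also~\cite{GL}). It may be
exchanged for an equivalent set which is better suited to the charges, and the
charged fields are then studied after the constraints have been factored out. We
consider the constraints defining a pairing state with pair function $1/z$.
The charged field which creates the distant end of a pair is very nonlocal, but
modulo the constraints it is local. Hence a charge neutral restriction on long
pairs is a local perturbation of the state. By the Pauli principle this
perturbation is exponentially small, even when the restriction is strong enough to
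leave only finitely many virtual states per bond.

Several ideas are borrowed. The pair function $1/z$ is that of Read and
Green~\cite{RG}. The approximately low rank of its far field is the basis of the fast
multipole method~\cite{GR}. Different scales are placed on different lattice lines as
in~\cite{Rob,BKE}, and computations are embedded as in~\cite{DRS}. Writing a ground
state as the exponential of a creation operator goes back in this context
to Kirkwood and Thomas~\cite{KT}.

In Sect.~2 we recall PEPS and the results which we quote, and in Sect.~3 we set up
the constraints. Sect.~4 states the main result and Sect.~5 constructs the example
behind it. The longer proofs are gathered in Sect.~6.

\section{Fundamentals of tensor networks}

We work on $\Z^2$ or on a torus $\Z^2/L\Z^2$. Lattice vectors are also read as
complex numbers $z$ of modulus $|z|$, and $\dist$ and $\diam$ refer to the maximum
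norm. Each site $x$ carries two fermion {\bf modes} $u=(x,\pm)$ of charge $\pm1$,
with annihilators $c_u$ and creators $\gamma_u:=c_u^*$. The empty state is $\Omega$,
and {\bf neutral} means of total charge zero. On tori we use antiperiodic boundary
conditions. When $L\to\infty$, the origin of $\Z^2$ is put at the centre of the
fundamental square $[0,L)^2$.

\subsection{Projected entangled pair states}

We use the Grassmann form of fermionic PEPS, cf.~\cite{KSVC,GVW}. Fix a set of $D$
{\bf labels} for the bonds. Each label specifies a finite set of directed fermion
{\bf lines} on the bond. Each line has a Grassmann generator $\eta$ at its
initial site and a generator $\bar\eta$ at its final site.

\begin{defi}
A {\bf tensor} of bond dimension $D$ assigns an even element to each choice of the
four labels around a site. This element is the product of the generators belonging
to the site with a polynomial in its two creators. The tensor is {\bf neutral} if the
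charge created equals the number of outgoing lines minus the number of incoming ones.

The {\bf PEPS} of the tensor on a torus is obtained by multiplying these elements over
all sites, replacing each $\eta\bar\eta$ by $1$, summing over the labels and applying the
result to $\Omega$. A {\bf seam condition} gives a weight $0$ or $\pm1$ to each
label on each bond crossing the boundary of the fundamental square.
\end{defi}

Note that a chain of lines from $u$ to $v$ contributes
\begin{equation}\label{chain}
(\gamma_u\eta_1)(\bar\eta_1\eta_2)\cdots(\bar\eta_r\gamma_v)\longmapsto\gamma_u\gamma_v ,
\end{equation}
and that crossings of chains produce no further signs, as all factors are even.

\subsection{Quoted results}

An even interaction $H=\sum_Xh_X$ {\bf decays exponentially} if
$\sup_x\sum_{X\ni x}\|h_X\|e^{\mu\diam X}<\infty$ for some $\mu>0$. For families of
interactions we require this uniformly. We will use the following facts.

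\begin{itemize}
\item[(Q1)] A unique ground state of such an interaction, with a uniform gap, has
uniformly exponentially decaying correlations~\cite{HK}.
\item[(Q2)] Along a smooth path of such interactions, neutral and with unique uniformly
gapped ground states, the Hall conductance is constant. (The states are related by
the spectral flow~\cite{BMNS}, under which it is invariant~\cite{KS}.) For free
fermions it is the Chern number divided by $2\pi$.
\item[(Q3)] Let polymers $\Gamma$ have activities $z(\Gamma)$ and a symmetric, reflexive
incompatibility relation $\not\sim$. Suppose that
$\sum_{\Gamma'\not\sim\Gamma}|z(\Gamma')|e^{a(\Gamma')}\le a(\Gamma)$ for all $\Gamma$.
Then the sum of $\prod z(\Gamma)$ over compatible families is the exponential of an
absolutely convergent sum over clusters. The absolute values of the terms containing a given
$\Gamma$ add up to at most $|z(\Gamma)|e^{a(\Gamma)}$, cf.~\cite{KP,U}.
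\end{itemize}
As (Q3) is an identity of power series, it also holds for commuting activities in a
Banach algebra.

\section{Kinematics for fermionic constraints}

Following~\cite{BG}, a state $\omega$ is a {\bf Dirac state} for a set $\mathcal C$ of
operators if $\omega(C^*C)=0$ for all $C\in\mathcal C$. Two constraint sets are
{\bf equivalent} if they select the same Dirac states.

Let $g$ be an antisymmetric matrix on a finite set of modes. The constraints
$c_u-(g\gamma)_u$ have a unique Dirac state $\omega_g$, given by the vector
\[
\Psi_g:=\exp\Big(\tfrac12\sum_{u,v}g(u,v)\gamma_u\gamma_v\Big)\Omega .
\]
The linear fields form a Hilbert space under $\{F^*,F'\}$, with an orthonormal basis
$(\varphi_\alpha)$ consisting of all $c_u$ and $\gamma_u$. It is the orthogonal sum of the
span of the constraints and the span of their adjoints. Let $\Pi$ project on the
second summand. Then $F^+:=\Pi F$ represents $F$ modulo the constraints.

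Put $R:=(1+g^*g)^{-1}$. The adjoint constraints are $\gamma+g^*c$, and
$\gamma=R(\gamma+g^*c)-Rg^*(c-g\gamma)$. Thus
\begin{equation}\label{plus}
\gamma^+=R(\gamma+g^*c),\qquad c^+=g\gamma^+,\qquad
\omega_g(\gamma_u\gamma_v)=-(Rg^*)(u,v).
\end{equation}
Define $e_\alpha^*:=\varphi_\alpha^+$. The $e_\alpha$ form an equivalent set of
constraints, with
\begin{equation}\label{car}
\{e_\alpha,e_\beta\}=0,\qquad \{e_\alpha,e_\beta^*\}=\Pi_{\alpha\beta},\qquad
\sum_\beta\Pi_{\alpha\beta}e_\beta=e_\alpha .
\end{equation}
Their advantage is that $\Pi$ can have short range when $g$ does not. They also make
sense on $\Z^2$ when the matrices $\Pi$ converge as $L\to\infty$.

For a finite set $I$ of indices, let $e_I^*$ be the product of the $e_\alpha^*$,
$\alpha\in I$, in a fixed order.

\begin{pro}\label{deform}
Let $\kappa>0$ and $K\ge2$, and assume
$\sum_\beta|\Pi_{\alpha\beta}|e^{2\kappa\dist(\alpha,\beta)}\le K-1$ for all $\alpha$.
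Let $T=\sum_It(I)e_I^*$, summed over nonempty $I$ of even size, satisfy
\begin{equation}\label{small}
\sup_\alpha\sum_{I\ni\alpha}|t(I)|\,K^{|I|}e^{\kappa\diam I}\le\frac1{2K^2}.
\end{equation}
Put $b_\alpha:=e_\alpha-[e_\alpha,T]$ and $H:=\sum_\alpha b_\alpha^*b_\alpha$. Then:
\begin{itemize}
\item[(i)] $H$ decays exponentially, with bounds depending only on $K$ and $\kappa$.
\item[(ii)] On a torus, $\ker H=\mathbb C\,e^T\Psi_g$ and $H^2\ge\frac12H$.
\item[(iii)] On $\Z^2$, the constraints $b_\alpha$ have at most one Dirac state.
\end{itemize}
\end{pro}

\section{Chiral order with finite bond dimension}

Our main result is:

\begin{teo}\label{main}
There are a neutral tensor of finite bond dimension, a sequence of tori with
$L\to\infty$, and seam conditions on them, whose PEPS $\Psi_L$ have the following properties.
\begin{itemize}
\item[(i)] Each $\Psi_L$ is nonzero and defines a translation invariant state. These
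states converge to a pure translation invariant state $\omega$ on $\Z^2$.
\item[(ii)] There is a smooth path $H_\lambda$, $0\le\lambda\le1$, of neutral, translation
invariant, exponentially decaying Hamiltonians on the tori, whose terms converge in norm as
$L\to\infty$. Each has a unique ground state and a gap of at least $1/2$. Here $H_0$ is a
free Chern insulator of Chern number $\pm1$, and the ground state of $H_1$ is $\Psi_L$.
On $\Z^2$, $\omega$ is the only state in which all the (positive) terms of $H_1$ vanish.
\item[(iii)] The state $\omega$ has exponentially decaying correlations and Hall
conductance $\pm1/2\pi$.
\end{itemize}
\end{teo}

\begin{cor}
Every integer multiple of $1/2\pi$ is the Hall conductance of a translation invariant
PEPS of finite bond dimension with exponentially decaying correlations. In this state the
reduced density matrix of a region $X$ has rank at most $D^{|\partial X|}$, where
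$\partial X$ is the set of bonds leaving $X$.
\end{cor}
\begin{proof}
Stack copies of $\omega$ or of its mirror image. The rank bound holds on each torus,
and rank cannot increase in a limit.
\end{proof}

\begin{rem}
\begin{itemize}
\item[(i)] The state $\omega$ is not Gaussian, so there is no conflict
with~\cite{DR,Read}.
\item[(ii)] The tensor is not injective, and its bond dimension is very large. Its labels
contain a rigid hierarchical pattern. The seam conditions fix this pattern and supply the
antiperiodic signs. The pattern leaves no trace in the physical state.
\item[(iii)] The Hamiltonian $H_1$ is not of finite range. We do not decide whether
a chiral PEPS can have a gapped parent Hamiltonian of finite range.
\end{itemize}
\end{rem}

\section{Example}

We construct the vectors $\Psi_L$ in four steps.

\step1
Fix an integer $j_0$, which is to be large compared with all absolute constants
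below. For each {\bf level} $j\ge j_0$ put
\[
\ell_j:=2^{30j},\qquad p_j:=2^{5j},\qquad N_j:=\ell_j/p_j=2^{25j},
\]
\[
w_j(z):=\max\{1-|z|^2/\ell_j^2,\,0\},\qquad \chi_j:=w_j^{p_j}.
\]
The tori have side $L=\ell_n$, where $n>j_0+1$. The squares of side $\ell_j$ in the standard
partition are the {\bf cells} of level $j$. A cell is the {\bf parent} of the $2^{60}$
cells of the preceding level which it contains, its {\bf children}.

\step2
We split the function $1/z$ into levels. Let $g_{j_0}(z):=\chi_{j_0}(z)/z$, with
$g_{j_0}(0):=0$. For $j>j_0$ let
\begin{equation}\label{terms}
g_j(z):=\begin{cases}
\displaystyle\frac{\bar z}{\ell_{j-1}^2}\sum_{0\le h<p_{j-1}}w_{j-1}(z)^h
-\frac{\bar z}{\ell_j^2}\sum_{0\le h<p_j}w_j(z)^h, & |z|<\ell_{j-1},\\[4mm]
\displaystyle\frac{\bar z}{\ell_j^2}\sum_{p_j\le h<\ell_j}w_j(z)^h, & \ell_{j-1}\le|z|<\ell_j,
\end{cases}
\end{equation}
and $g_j(z):=0$ otherwise. Summing the geometric series gives
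$g_j=(\chi_j-\chi_{j-1})/z+\epsilon_j$, where $\epsilon_j$ is supported in $|z|<\ell_j$ and
$|\epsilon_j|\le\exp(-2^{-60}\ell_j)$. Hence
\begin{equation}\label{tail}
g:=\sum_{j\ge j_0}g_j=\frac1z+\sum_{j>j_0}\epsilon_j,\qquad
g_{\ge i}:=\sum_{j\ge i}g_j=\frac{1-\chi_{i-1}}z+\sum_{j\ge i}\epsilon_j\quad(i>j_0),
\end{equation}
with value $0$ at $z=0$. All these functions are odd.

\step3
On the torus we keep the levels $j<n$. We replace $g_n$ by $g_n+\dots+g_{6n}$, omitting
from~\eqref{terms} all terms with $h\ge L$, and we discard the higher levels. To each of the
resulting functions $g_j$ we associate the antisymmetric matrix
\[
g_j\big((x,\sigma),(y,\sigma')\big):=(1-\delta_{\sigma\sigma'})
\sum_{r\in\Z^2}(-1)^{r_1+r_2}g_j(x-y+Lr).
\]
On the torus, $g$ and $g_{\ge i}$ denote the sums of these matrices over $j_0\le j\le n$
and $i\le j\le n$ respectively. We put $q_i:=g-g_{\ge i}$. All these matrices and their
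adjoints commute.

A {\bf block} of level $i>j_0$ is a square of side $\ell_{i-1}/p_{i-1}$ in the standard
partition. Let $P_i$ be the orthogonal projection on those functions of $(x,\sigma)$
which, on each block and for each $\sigma$, are polynomials in $x$ of degree less than
$p_{i-1}$.

\begin{pro}\label{kernels}
There are $C,\kappa_0>0$, independent of $j_0$ and $n$, such that:
\begin{itemize}
\item[(i)] The entries of $R$, $Rg$, $Rg^*$ and $\Pi$ are bounded by $Ce^{-\kappa_0\dist}$.
They converge as $n\to\infty$, and the limit of $\omega_g$ is a free Chern insulator with
Chern number $\pm1$.
\item[(ii)] Let $j_0<i\le n$, and let $M$ be $g_{\ge i}R$ or $g_{\ge i}Rg^*$. Then
\[
|M(u,v)|\le\ell_i^Ce^{-\kappa_0(\dist(u,v)-\ell_i)_+},\qquad
\big|\big((1-P_i)M\big)(u,v)\big|\le e^{-40p_i}.
\]
\end{itemize}
\end{pro}

\step4
A {\bf matching} is a set of disjoint pairs $(u,v)$ of modes, with $u$ of charge $+1$ and $v$ of
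charge $-1$, where each pair is given a level $j\in[j_0,n]$. For $i>j_0$ let $X_i$ be the set of
modes which lie in pairs of level at least $i$. The matching is {\bf admissible} if, for
all $j_0<i\le n$,
\begin{equation}\label{adm}
\text{each $u\in X_i$ has at most $N_i$ elements of $X_i$ within distance $\ell_i$.}
\end{equation}
Define
\begin{equation}\label{state}
\Psi_L:=\sum_{\text{admissible matchings}}\ \prod_{(u,v,j)}g_j(u,v)\,\gamma_u\gamma_v\;\Omega .
\end{equation}
Without the restriction~\eqref{adm} this would be $\Psi_g$. The definition does not
refer to cells or blocks, so $\Psi_L$ is translation invariant. It is also neutral.

Put $\kappa:=\min\{\kappa_0/6,\,1/100\}$. By Proposition~\ref{kernels}(i) we can fix $K$ as in
Proposition~\ref{deform}, independently of $j_0$ and $n$.

\begin{pro}\label{expansion}
The vector $\Psi_L$ is a nonzero multiple of $e^{T}\Psi_g$, where $T=\sum_It(I)e_I^*$ is
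neutral, translation invariant and satisfies~\eqref{small}. Each $t(I)$ converges as
$n\to\infty$.
\end{pro}

\begin{pro}\label{peps}
There is a neutral tensor of finite bond dimension, independent of $n$, whose PEPS
for suitable seam conditions is $\Psi_L$.
\end{pro}

\section{Proofs}

Below, $C$ and $c$ denote positive constants which may change from line to line. They do not
depend on $j_0$, on $n$ or on the level.

\subsection*{Proof of Proposition~\ref{deform}}

Put $\delta:=1/2K^2$ and
\[
r_\alpha:=[e_\alpha,T]=\sum_\beta\Pi_{\alpha\beta}\sum_{I\ni\beta}\pm t(I)\,e^*_{I\setminus\beta}.
\]

{\bf (i)} Substitute $e^*_\beta=\sum_{\beta'}\varphi_{\beta'}\Pi_{\beta'\beta}$. By the
hypotheses, $b_\alpha$ becomes a sum of odd monomials in the $\varphi$'s whose coefficients are
uniformly summable against $e^{\kappa s}$, where $s$ is the largest distance from
$\alpha$ to a factor. The claim for $b_\alpha^*b_\alpha$ follows.

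{\bf (ii)} As $r_\alpha$ commutes with $T$, we have $b_\alpha=e^Te_\alpha e^{-T}$. This
identifies the kernel. By~\eqref{car} it also shows that the $b_\alpha$ anticommute and that
$\sum_\beta\Pi_{\alpha\beta}b_\beta=b_\alpha$. Since $\{e_\alpha,r_\beta^*\}=0$, we get
$\{b_\alpha,b_\beta^*\}=\Pi_{\alpha\beta}+\{r_\alpha,r_\beta^*\}$. Hence
\[
H^2=H+\sum_{\alpha,\beta}b_\alpha^*\{r_\alpha,r_\beta^*\}b_\beta
+\sum_{\alpha,\beta}(b_\beta b_\alpha)^*(b_\beta b_\alpha).
\]
For $I,J$ of odd size we have
$\|\{e_I^*,e_J\}\|\le\sum_{\alpha\in I,\,\beta\in J}|\Pi_{\alpha\beta}|$. Therefore
$\sum_\beta\|\{r_\alpha,r_\beta^*\}\|\le K^3\delta^2\le\frac12$. By the Schur test the
second term is at least $-\frac12H$.

{\bf (iii)} Let $\Delta$ be the difference of two Dirac states, and put
$s:=\sup_{I,J}|\Delta(e_I^*e_J)|\le2$. If $J\ne\emptyset$, the constraint allows us to replace
the last factor $e_\alpha$ of $e_I^*e_J$ by $r_\alpha$. Now restore the normal order. Each creator
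from $r_\alpha$ either passes the remaining annihilators or is contracted with one of them,
and the absolute values of the resulting coefficients add up to at most $K$ per creator.
Thus $|\Delta(e_I^*e_J)|\le K\delta s$. Taking adjoints covers $J=\emptyset\neq I$,
and $\Delta(1)=0$. So $s=0$. As the $e_I^*e_J$ span a dense subalgebra, $\Delta=0$. \qed

\subsection*{Proof of Proposition~\ref{kernels}}

We first prove the statements for the convolution operators on $\Z^2$.

{\bf (a) The symbol.} The smooth function $f(z):=(1-e^{-|z|^2})/z$ satisfies
$\partial_{\bar z}f=e^{-|z|^2}$, so its Fourier transform on $\R^2$ is
$-2\pi\ii\,e^{-|\xi|^2/4}/(\xi_1+\ii\xi_2)$. By~\eqref{tail}, $g-f$ decays exponentially on
$\Z^2$. Poisson summation shows that $g$ has an integrable symbol $m(\xi)$. This symbol is real
analytic for $\xi\notin2\pi\Z^2$, and $m(\xi)+2\pi\ii/(\xi_1+\ii\xi_2)$ is real analytic near $0$.

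So $m$ is a real analytic map from the momentum torus to the Riemann sphere. The value
$\infty$ is regular and has one preimage, hence the degree is $\pm1$. The functions
\begin{equation}\label{symbols}
\frac1{1+|m|^2},\qquad\frac m{1+|m|^2},\qquad\frac{\bar m}{1+|m|^2}
\end{equation}
are real analytic. They extend to a complex strip, with width and bound independent of $j_0$,
because the symbol of $\sum\epsilon_j$ tends to zero on a fixed strip as $j_0\to\infty$.
With~\eqref{plus} this gives the decay in (i).

Exchange creators and annihilators for the modes of charge $-1$. Then $\omega_g$ fills
one band of a two band model, namely the graph of $m$. Its Chern number is the degree of $m$,
up to sign.

Now $q_i$ has range less than $\ell_i$ and $\ell^1$-norm at most $C\ell_i^2$. So
$g_{\ge i}=g-q_i$ gives the first bound of (ii).

{\bf (b) Smoothness.} For $\ell=\ell_j$ and $p=p_j$, the function $G:=(1-\chi_j)/z$ is of class
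$C^{p-1}$ on $\R^2$. It equals $1/z$ for $|z|\ge\ell$. For $|z|\le\ell$ it is a polynomial in
the two real coordinates, and this polynomial is bounded by $C^p/\ell$ on the complex polydisc of
radius $2\ell$. By Cauchy's estimates,
\begin{equation}\label{deriv}
|\partial^\nu G(z)|\le C^p(p-1)!\,\max\{\ell,|z|\}^{-p}\qquad\text{for }|\nu|=p-1 .
\end{equation}
On any square of side $\ell/p$, therefore, $G$ is within $(C/p)^{p-1}$ of a polynomial of
degree less than $p$. Take $j=i-1$, so that $p_i=32p$. For large $j_0$ this error, and also
$\sum_{j\ge i}|\epsilon_j|$, is less than $e^{-44p_i}$.

The kernel of $M$ is the convolution of $g_{\ge i}$ with a kernel of $\ell^1$-norm at most
$C$. So on each block it is within $Ce^{-44p_i}$ of a polynomial of degree less than $p$.
The norm of $1-P_i$ on $\ell^\infty$ is at most $\ell_i$. Hence
$|((1-P_i)M)(u,v)|\le e^{-42p_i}$.

{\bf (c) The torus.} The allowed momenta lie in $(2\pi/L)(\Z+\frac12)^2$, so that
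$|1-e^{\ii\xi_1}|\ge1/L$. We claim that at these momenta the changes made in Step~3 alter the
symbols of $g$ and $g_{\ge i}$ by $O(e^{-cL})$.

The omitted terms with $h\ge L$, and the $\epsilon_j$ with $j>6n$, have total $\ell^1$-norm
$O(e^{-cL})$. It remains to consider $G=(1-\chi_{6n})/z$, for which $p=L$ and $\ell=L^6$. Sum by parts
$p-1$ times in the first coordinate and use~\eqref{deriv}. This bounds its symbol by
$L^6(CL^{-4})^{L-1}$, which proves the claim.

The functions~\eqref{symbols} are Lipschitz in $m$, and $q_i$ is not changed in Step~3. So each
matrix in the proposition differs by $O(e^{-cL})$ from the antiperiodic sum of its
counterpart on $\Z^2$. Since $\ell_i\le L$, this gives (i) and the first bound of (ii), with
a smaller $\kappa_0$.

For the second bound, apply (b) to the boundedly many translates within distance $4L$.
By the first bound the other translates contribute $O(e^{-cL})$. Finally
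$e^{-cL}\le e^{-42p_i}$, since $p_i\le L^{1/6}$. \qed

\subsection*{Proof of Proposition~\ref{expansion}}

{\bf (a) Inclusion and exclusion.} Let $\Theta_i(X)$ be $1$ if $X$ satisfies~\eqref{adm} at
level $i$, and $0$ otherwise. Then
\[
\Theta_i(X)=\sum_{S\subseteq X}\theta_i(S),\qquad
\theta_i(S):=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\Theta_i(S'),\qquad|\theta_i(S)|\le2^{|S|}.
\]
Call two modes adjacent if their distance is at most $\ell_i$. The function $\Theta_i$
factorises over connected components, hence so does $\theta_i$.

Call a set of $N_i+1$ modes, all within distance $\ell_i$ of one of them, a crowd. If some
$v\in S$ lies in no crowd contained in $S$, then $\Theta_i(S'\cup\{v\})=\Theta_i(S')$ for all
$S'\subseteq S$, so that $\theta_i(S)=0$. Let $S$ be nonempty and connected, with
$\theta_i(S)\ne0$. Then every cell of level $i$ which meets $S$ has more than $N_i$ elements of $S$ in the
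$5\times5$ cells around it. Thus
\begin{equation}\label{crowd}
|S|>N_i,\qquad S\text{ meets at most }25|S|/N_i\text{ cells},\qquad\diam S\le25p_i|S| .
\end{equation}

{\bf (b) A Gaussian representation.} Introduce auxiliary Grassmann variables
$\psi_{u,i}$, $\bar\psi_{u,i}$, anticommuting with all creators and annihilators. Let $\E$ be the
linear functional defined by Wick's rule from
\[
\E(\psi_{u,i}\psi_{v,j})=0,\qquad
\E(\bar\psi_{u,i}\psi_{v,j})=\delta_{uv}1_{i<j},\qquad
\E(\bar\psi_{u,i}\bar\psi_{v,j})=-g_{\ge\max(i,j)}(u,v).
\]
Given sets $S_i$, we claim that the part of $\Psi_g$ which comes from matchings with
$S_i\subseteq X_i$ for all $i$ is
\begin{equation}\label{insert}
\E\prod_i\prod_{u\in S_i}(\gamma_u+\psi_{u,i})\big((g_{\ge i}\gamma)_u+\bar\psi_{u,i}\big)\,\Psi_g .
\end{equation}
Suppose that $u$ occurs at the levels $i_1<\dots<i_k$. Then $\psi_{u,i_1}$ has no
partner, so the first factor must supply $\gamma_u$. As $\gamma_u^2=0$, the later factors must supply
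$\psi_{u,i_2},\dots,\psi_{u,i_k}$. These are forced to contract with
$\bar\psi_{u,i_1},\dots,\bar\psi_{u,i_{k-1}}$ respectively, each with value $1$. What remains is
$\gamma_u((g_{\ge i_k}\gamma)_u+\bar\psi_{u,i_k})$.

The first summand here pairs $u$, at a level at least $i_k$, with a mode outside
$\bigcup S_i$. A contraction of two of the remaining $\bar\psi$'s pairs two modes of
$\bigcup S_i$, at a level permitted for both. The sign is correct because
$\gamma_u\bar\psi\gamma_v\bar\psi'=-\gamma_u\gamma_v\bar\psi\bar\psi'$. All other pairs are
supplied by $\Psi_g$. This proves the claim.

Now we work modulo the constraints. By Wick's theorem and~\eqref{plus}, we may replace $\gamma$
in~\eqref{insert} by $\gamma^+$ plus an independent Gaussian Grassmann field with covariance
$-Rg^*$. Write $A_{u,i}$ and $B_{u,i}$ for the two factors in~\eqref{insert} after this
replacement. Then $\Psi_L=Z\Psi_g$, where
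\begin{equation}\label{Z}
Z:=\E\prod_i\Big(\sum_S\theta_i(S)\prod_{u\in S}A_{u,i}B_{u,i}\Big).
\end{equation}
The fields $A_{u,i}$ and $B_{u,i}$ have means $\gamma_u^+$ and $(g_{\ge i}\gamma^+)_u$. These are
combinations of the $e_\alpha^*$, with coefficient matrices $(R,Rg^*)$ and
$(g_{\ge i}R,\,g_{\ge i}Rg^*)$ respectively. The covariances are
\begin{equation}\label{cov}
\begin{aligned}
\langle A_{u,i}A_{v,j}\rangle&=-(Rg^*)(u,v),\\
\langle B_{u,i}A_{v,j}\rangle&=-(g_{\ge i}Rg^*)(u,v)+\delta_{uv}1_{i<j},\\
\langle B_{u,i}B_{v,j}\rangle&=(g_{\ge i}Rg^*g_{\ge j}-g_{\ge i})(u,v)
=-(g_{\ge i}R+g_{\ge i}Rg^*q_j)(u,v)\qquad(i\ge j).
\end{aligned}
\end{equation}
In the last line the long range parts have cancelled.

{\bf (c) The Pauli principle.} Split $B_{\cdot,i}=B'_{\cdot,i}+B''_{\cdot,i}$, where
$B'_{\cdot,i}:=P_iB_{\cdot,i}$. The $B'_{u,i}$ in one block are linear combinations of at most
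$2p_{i-1}^2$ anticommuting elements, and a cell contains $2^{60}p_{i-1}^2$ blocks. Let $S$ be
as in~\eqref{crowd}. Then any product of more than $Cp_i^4|S|/N_i$ of the fields $B'_{u,i}$,
$u\in S$, vanishes. This number is less than $|S|/2$.

Define a {\bf vertex} to be a triple $(i,S,S'')$, with $S$ as in~\eqref{crowd},
$S''\subseteq S$ and $|S''|\ge|S|/2$. Its $2|S|$ {\bf legs} are the fields $A_{u,i}$ for $u\in S$,
$B''_{u,i}$ for $u\in S''$, and $B'_{u,i}$ for $u\in S\setminus S''$. Its value is $\theta_i(S)$
times the product of its legs. Two vertices are incompatible if they have the same level $i$ and
their sets are within distance $\ell_i$. We have shown that $Z$ is obtained by applying $\E$ to
the sum, over compatible families of vertices, of the products of their values.

Give a leg $s$ of level $i$ the weight $\lambda_s:=e^{p_i}$ if it is of type $A$ or $B'$, and
$\lambda_s:=e^{-8p_i}$ if it is of type $B''$. Then the legs of a vertex satisfy
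\begin{equation}\label{pauli}
\prod_s\lambda_s\le e^{-5p_i|S|/2}.
\end{equation}
For legs $s,s'$ at $u,v$, of levels $i,j$, put
\[
d(s,s'):=(\dist(u,v)-2\ell_i-2\ell_j)_+,\qquad d(s,\alpha):=(\dist(u,\alpha)-2\ell_i)_+ .
\]
Write the mean of $s$ as $\sum_\alpha\mu(s,\alpha)e_\alpha^*$. We claim that
\begin{equation}\label{lines}
|\langle ss'\rangle|\le\lambda_s\lambda_{s'}e^{-(p_i+p_j)/4}e^{-3\kappa d(s,s')},\qquad
|\mu(s,\alpha)|\le\lambda_se^{-p_i/4}e^{-3\kappa d(s,\alpha)} .
\end{equation}
Let $i\ge j$. By~\eqref{cov} and Proposition~\ref{kernels} we always have
$|\langle ss'\rangle|\le\ell_i^Ce^{-6\kappa d(s,s')}$. If no leg of level $i$ among $s,s'$ has
type $B''$, this suffices: since $p_i\ge32p_j$ when $i>j$, we then have
$\lambda_s\lambda_{s'}e^{-(p_i+p_j)/4}\ge e^{p_i/4}$.

Otherwise we may assume that $s$ has type $B''$. The term $\delta_{uv}$ of~\eqref{cov} is then
absent, and Proposition~\ref{kernels}(ii) gives also
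$|\langle ss'\rangle|\le\ell_i^Ce^{-40p_i}$. The geometric mean of the two bounds suffices,
because $\lambda_s\lambda_{s'}e^{-(p_i+p_j)/4}\ge e^{-17p_i}$. The proof for $\mu$ is the same.

Summing~\eqref{lines} over positions and levels, we get for large $j_0$
\begin{equation}\label{sums}
\sum_{s'}\frac{|\langle ss'\rangle|}{\lambda_s\lambda_{s'}}\,e^{2\kappa d(s,s')}\le1,\qquad
K\sum_\alpha\frac{|\mu(s,\alpha)|}{\lambda_s}\,e^{2\kappa d(s,\alpha)}\le1 .
\end{equation}

{\bf (d) The cluster expansion.} Evaluate $\E$ by Wick's rule. Each leg is either contracted with
another leg or replaced by some $\mu(s,\alpha)e^*_\alpha$, in which case we call it external. A
{\bf polymer} $\Gamma$ is a connected diagram of this kind on pairwise compatible vertices.
Its activity is a number $z(\Gamma)$ times a product of an even number $k(\Gamma)$ of the
$e_\alpha^*$. So the activities commute, and $Z$ is the partition function of these polymers,
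where two polymers are incompatible if some of their vertices are.

Let $a(\Gamma)$ be the sum of $|S|$ over the vertices of $\Gamma$. Let $d(\Gamma)$ be the sum of
$29p_i|S|$ over its vertices, $d(s,s')$ over its contractions and $d(s,\alpha)$ over its
external legs. By~\eqref{crowd}, the $2\ell_i$-neighbourhood of $S$ has diameter at most
$29p_i|S|$. So the vertices and external indices of any cluster lie in a set of diameter at most
$\sum d(\Gamma)$. Put
\[
\hat z(\Gamma):=|z(\Gamma)|\,K^{k(\Gamma)}e^{2\kappa d(\Gamma)} .
\]
We claim that, for each mode $u$ and level $i$,
\begin{equation}\label{root}
\sum_{\Gamma\text{ has a vertex }(i,S,S'')\text{ with }u\in S}\hat z(\Gamma)e^{a(\Gamma)}\le2e^{-\ell_i}.
\end{equation}
Move the weights $\lambda_s$ from the legs to the vertices. There are at most $(C\ell_i^2)^k$
connected sets of size $k$ which contain $u$. By~\eqref{pauli}, the total weight of the vertices
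of level $i$ containing $u$, with an extra factor $4$ for each leg, is at most
\begin{equation}\label{vert}
\sum_{k>N_i}\big(C\ell_i^2\,e^{58\kappa p_i}\,e^{-5p_i/2}\big)^k
\le\sum_{k>N_i}e^{-p_ik}\le2e^{-\ell_i}\le1 .
\end{equation}
Choose a spanning tree of each polymer, rooted at the given vertex, and orient the other
contractions arbitrarily. A leg is then of one of four kinds: it is external, it starts a
contraction outside the tree, it ends a contraction, or it starts a branch of the tree.

By~\eqref{sums} each of the first two kinds contributes at most $1$, and the third
contributes $1$. The fourth contributes at most $1$ by~\eqref{sums}, \eqref{vert} and induction on
the depth of the branch. So a factor $4$ per leg covers all cases, and~\eqref{vert}
gives~\eqref{root}.

It follows that
\[
\sum_{\Gamma'\not\sim\Gamma}\hat z(\Gamma')e^{a(\Gamma')}
\le\sum_{(i,S,S'')\in\Gamma}C|S|\,\ell_i^2e^{-\ell_i}\le a(\Gamma).
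\]
By (Q3), $Z$ is the exponential of a sum over clusters. Let $T=\sum t(I)e_I^*$ be this sum
without its scalar term.

Apply the bound of (Q3) to the activities $\hat z$. By~\eqref{root}, the clusters with a vertex
containing $u$ have total weight at most $\sum_{i>j_0}2e^{-\ell_i}$. If such a cluster
contributes to $t(I)$ and $\alpha\in I$, then both $\diam I$ and $\dist(u,\alpha)$ are at most
$\sum d(\Gamma)$. Hence
\[
\sum_{I\ni\alpha}|t(I)|K^{|I|}e^{\kappa\diam I}
\le\sum_ue^{-\kappa\dist(u,\alpha)}\sum_{i>j_0}2e^{-\ell_i},
\]
which gives~\eqref{small} for large $j_0$.

The same estimate shows that clusters with large $\sum d(\Gamma)$ contribute little, uniformly
in $n$. Each fixed cluster has a limit by Proposition~\ref{kernels}(i), as
$g_{\ge i}=g-q_i$. So $t(I)$ converges.

Finally, $Z$ is the only polynomial in the $e_\alpha^*$ with $Z\Psi_g=\Psi_L$. Thus $Z$, and with it
$T$, is neutral and translation invariant. \qed

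\subsection*{Proof of Proposition~\ref{peps}}

{\bf (a) Lists.} In~\eqref{state}, expand the weight of each pair of level $j>j_0$ into a sum
over displacements $z=x-y+Lr$ and over the terms $\pm\bar z\ell^{-2}w(z)^h$
of~\eqref{terms}. Here $h<\ell_j$ in all cases, including $j=n$.

For a cell $Q$ of level $j>j_0$, form the sorted list of the elements of $X_j$ in $Q$. The {\bf record}
of such a mode contains its position in $Q$ and its charge. If its pair has level greater than $j$,
the record is marked ``up''. Otherwise it contains the displacement $z$ and, if the charge is $+1$,
the chosen term. A record has $O(j)$ bits, and by~\eqref{adm} a list has at most $N_j$ records.

Conversely, consider a system of such lists, with no mark ``up'' at level $n$. It describes the pairs of
level greater than $j_0$ of an admissible matching, and does so uniquely, exactly when:
\begin{itemize}
\item[(1)] for $j>j_0+1$, the modes listed by a cell of level $j$ are those marked ``up'' by its children;
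\item[(2)] each record with a displacement has a partner of the same level, with the
opposite charge and the same displacement, at the other end of that displacement;
\item[(3)] each record of level $j$ has at most $N_j$ records of level $j$ within distance $\ell_j$.
\end{itemize}
For $j<n$, conditions (2) and (3) involve only a cell and its eight neighbours. For $j=n$ there is
one cell, and we check them within its list, modulo $L$.

{\bf (b) A network of nodes.} For each $j_0<j\le n$ divide the torus into squares of side $4^j$,
called {\bf nodes}. A cell of level $j$ is then an array of $2^{28j}\times2^{28j}$ nodes, whose rows
and columns we number from $0$. Link each node to its four neighbours. Link each node of level
$j+1$ also to the node of level $j$ in its lower left corner.

A link will carry a string of $O(j)$ bits and $O(1)$ fermion lines. The strings tell a node its
level $j$, whether $j=n$, and its position modulo $\ell_{j+1}$. These data are fixed on the seams and
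checked between neighbours. From its strings a node computes a weight and a rule for joining its
fermion lines, by one fixed algorithm in time polynomial in $j$. The real and imaginary parts of a
weight lie in $[-1,1]$ and have $O(j)$ binary digits. A failed check gives weight $0$. We now
describe what the nodes do.

{\it Storage.} The $s$-th record of a cell, or a blank, is written along its row $s$ and column $s$.
The two copies are compared where they cross, and adjacent rows check that the list is sorted.
Adjacent cells have aligned rows or columns, so a list can be copied to the next cell and held
there in the same way, on a separate track.

The list of a parent passes from its nodes $(s,s)$ to the nodes $(4s,4s)$ of its lower left child,
which holds it on the rows and columns $4s$. There is room for this, as $4N_{j+1}\le2^{28j}$.
With a bounded number of tracks, each cell holds the lists of its eight neighbours, and each lower
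left child holds the lists of its parent and of all the children of that parent.

{\it Checks.} Any two records held in a cell meet where the row of one crosses the column of the
other. A counter running along a row can therefore count the records of a given list which stand
in a given relation to the record of that row. Such counters verify (1)--(3).

{\it Weights.} Give the $s$-th record the $s$-th band of $2^{3j}$ rows. Column $s$ crosses
this band and passes the record to all its $2^{31j}>\ell_j$ nodes. If the record contains the term
$\pm\bar z\ell^{-2}w(z)^h$, then the first node of the band has weight $\pm\bar z\ell^{-2}$ and the next
$h$ nodes have weight $w(z)$. These numbers have the required form, since $\ell$ is a power of two
with $O(j)$ digits. At level $n$ we include the sign $(-1)^{r_1+r_2}$ in the first weight.

{\it Fermion lines.} Two records are to be joined if they are partners, or if they describe the
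same mode at consecutive levels. We let them meet at a designated node: for partners, in the
cell of the positive end, and otherwise in the lower left child. The tracks carrying a given
record form a tree, rooted at the diagonal node where it was first written. We run a fermion line
along the two trees, from one root through the meeting node to the other root.

Whether a track is used is determined by local rules, starting from the leaves of its tree. At each
root the two arriving lines are joined. Lines are directed from the positive to the negative
end of the pair.

All strings and lines are uniquely determined by the lists. So each admissible system of
lists is counted once, with the correct weight.

{\bf (c) Embedding in the lattice.} Let $v(x)$ be the exponent of $2$ in $x$. Reserve for level $j$ the
lattice rows and columns whose coordinate has $v=j$. Each bond then serves at most one level.
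Where a row and a column of level $j$ cross we put a {\bf gate}. At other crossings the labels pass
straight through, apart from the transfers described below.

A node of level $j$ contains $2^{j-1}\times2^{j-1}$ gates. We use them as the space-time diagram of a
fixed Turing machine which runs the algorithm of the node. This takes finitely many labels, and
there is enough space and time when $j_0$ is large.

The strings are written one symbol per lattice line, starting at the lower left corner of the node. Those
of vertical links run along the columns to the bottom row. Those of horizontal links run along the rows
to a diagonal signal sent from the corner, and then down to the bottom row. The string shared with
a node of level $j+1$ is transferred where the bottom row crosses the columns of level $j+1$.

To produce a weight $W/2^k$, the machine guesses $k$ bits, each guess having weight $\frac12$, and
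accepts if the guessed integer is less than $W$. A further guess, with weight $\pm1$ or $\pm\ii$,
chooses between the real and the imaginary part. Otherwise the machine is deterministic.

The fermion lines of a node run along its first row and first column. They are joined at the
corner gate, according to a finite instruction which the machine checks. Lines to level $j+1$ turn
at the first column of that level.

It remains to let every site recognise its role from finitely many labels. Each row and each
column carries constant flags. They state whether it has a level in $(j_0,n]$, and whether it is the
first line of its level in a node of that level, or in a node of the next level.

Let $\phi(t)$ be $v(t)$ modulo $3$, with a special value for $t\equiv0$ modulo $L$. We supply the site $(x,y)$
with the values of $\phi$ at $x$, $y$, $x\pm y$ and $x\pm2y$. Each of these values is constant along
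a lattice direction, so it can be propagated by finitely many labels. If $v(x)=v(y)$, then one
of $x\pm y$ has exponent $v(x)+1$. Otherwise both have exponent $\min\{v(x),v(y)\}$. So on the lines in use,
\[
v(x)=v(y)\quad\hbox{iff}\quad\phi(x)=\phi(y)\ \hbox{ and }\ \phi(x)+1\in\{\phi(x+y),\phi(x-y)\}.
\]
Replacing $y$ by $2y$ detects $v(x)=v(y)+1$. The seam conditions set all these flags to their intended
values, and this determines them everywhere.

{\bf (d) The lowest level.} We must still sum over the pairs of level $j_0$, create the modes listed
at level $j_0+1$, and join these modes to their records by fermion lines. This is a rule of bounded
range, and it is periodic with period $\ell_{j_0+1}$. We implement it by including in the labels the position
modulo this period and all data within that range.

We now have one tensor with finitely many labels, independent of $n$. It is neutral, since each
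chain of lines starts at a creator of charge $+1$ and ends at one of charge $-1$.
By~\eqref{chain}, each pair contributes $\gamma_u\gamma_v$. For a pair of level $j<n$, the lift of its
chain to the plane joins two points which differ by its displacement. So a seam weight $-1$ for each
crossing line gives the sign $(-1)^{r_1+r_2}$. The chains of level $n$ do not cross the seams. The PEPS
is therefore~\eqref{state}. \qed

\subsection*{Proof of Theorem~\ref{main}}

Fix $j_0$ large enough for Propositions~\ref{kernels}--\ref{peps}. Then $\Psi_L$ is the PEPS of a
fixed neutral tensor, and it is a nonzero multiple of $e^T\Psi_g$.

Let $H_\lambda$ be the Hamiltonian which Proposition~\ref{deform} associates with $\lambda T$. It is
quadratic in $\lambda$, neutral, translation invariant and exponentially decaying. Its
unique ground state is $e^{\lambda T}\Psi_g$, and its gap is at least $1/2$. By
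Proposition~\ref{kernels}(i), $H_0=\sum e_\alpha^*e_\alpha$ is a Chern insulator with Chern number $\pm1$.

The $\Pi_{\alpha\beta}$ and $t(I)$ converge as $n\to\infty$, with uniform exponential bounds, so each
$b_\alpha$ converges in norm. Any limit point of the ground states of $H_\lambda$ is thus a Dirac state for
the limiting constraints. By Proposition~\ref{deform}(iii) there is only one such state, so the ground
states converge. The limit is translation invariant, and it is pure because the Dirac states form a
face of the state space. This proves (i) and (ii). Part (iii) now follows from (Q1) and (Q2). \qed

\end{document}
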